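# The exact growth of rectangular Fourier sums, and sharp conditions for almost everywhere Pringsheim convergence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the maximal operator of the rectangular Fourier sums of order at most $N$ on $\mathbb T^d$ has $L^p$ norm of exact order $(\log N)^{\lfloor d/2\rfloor}$, for every $d\ge2$ and $1<p<\infty$. This gives a necessary and sufficient condition on the $L^p$ modulus of continuity for almost everywhere Pringsheim convergence, and the exact radial Weyl multiplier, in every dimension. We also close the gap between the theorems of Bakhbukh–Nikishin (1973) and Oskolkov (1974): for continuous functions of $2m$ variables, the exact condition is $\omega(\delta)=o(\log^{-m}(1/\delta))$.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$ and $e(y)=e^{2\pi iy}$. Throughout,
$$m=\lfloor d/2\rfloor .$$
For $f\in L^1(\mathbb T^d)$ put
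$$S_{\mathbf n}f(x)=\sum_{|\nu_1|\le n_1,\dots,|\nu_d|\le n_d}\hat f(\nu)e(\nu\cdot x),\qquad S_N^*f=\max_{n_1,\dots,n_d\le N}|S_{\mathbf n}f|.$$
Convergence always means Pringsheim convergence, as $\min_j n_j\to\infty$. For a modulus of continuity $\omega\not\equiv0$, let $H_p^\omega$ be the class of $f\in L^p(\mathbb T^d)$ with $\omega(f,\delta)_p=O(\omega(\delta))$. For $p=\infty$ the functions are taken to be continuous.

Fefferman [5] showed that the double Fourier series of a continuous function can diverge almost everywhere. The question is then how much smoothness restores convergence. The best previous results known to me are the following.

* **Maximal inequalities.** The Kaczmarz–Kojima theorem (see [7, 8]) gives $\|S_N^*\|_{2\to2}\lesssim(\log N)^{d/2}$. Goginava [7] obtained the exponent $d/p$ for $1\le p\le2$. The Carleson–Hunt theorem [4, 10] gives the exponent $d-1$ for all $1<p<\infty$. These bounds and their interpolates match the known examples only when $d=2$, or when $p=2$ and $d$ is even. For $d=2$ the exact Weyl multiplier is due to Sjölin [15] and Nikishin [13].
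* **Integral moduli.** For $d=2$, Masyutin [12] proved almost everywhere convergence when $\int_0\omega(f,\delta)_p^p\log^{p-1}(1/\delta)\,d\delta/\delta<\infty$. For general $d$ and $p\le 2$, Goginava [7, 8], refining theorems of Zhizhiashvili, gave sufficient conditions at the scale $\log^{-d/p}(1/\delta)$.
* **Uniform moduli.** For $d=2m$, the condition $\omega(f,\delta)_\infty=O(\log^{-m}(1/\delta))$ is not sufficient, by Bakhbukh–Nikishin [1] for $d=2$ and Bakhvalov [2] in general. For $d=2$, Oskolkov [14] proved that
$$\omega(f,\delta)_\infty=o\Big(\frac1{\log(1/\delta)\,\log\log\log(1/\delta)}\Big)$$
is sufficient. The triple logarithm is still present in the recent BMO extension [9].

**Theorem 1.** *For $d\ge2$, $1<p<\infty$ and $N\ge2$,*
$$c_{d,p}(\log N)^{m}\le\|S_N^*\|_{L^p(\mathbb T^d)\to L^p(\mathbb T^d)}\le C_{d,p}(\log N)^{m}.$$

**Theorem 2.** *If $d=2m$ and $N\ge 2$, then*
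$$\big|\{S_N^*f>C_d(\log N)^m\|f\|_\infty\}\big|\le C_d(\log N)^{-1/2}.$$

In Theorem 2 the measure tends to zero although the constant in the threshold is fixed.

**Theorem 3.** *Let $d\ge2$.*

*(a) Let $1<p<\infty$. The Fourier series of every $f\in H_p^\omega$ converges almost everywhere if and only if*
$$\int_0^{1/2}\omega(\delta)^p\Big(\log\frac1\delta\Big)^{mp-1}\frac{d\delta}\delta<\infty.$$

*(b) Let $d$ be even. The Fourier series of every $f\in H_\infty^\omega$ converges almost everywhere if and only if $\omega(\delta)=o(\log^{-m}(1/\delta))$.*

*(c) The condition $\sum_\nu|\hat f(\nu)|^2\log^{2m}(2+|\nu|)<\infty$ implies almost everywhere convergence. No weight that is $o(\log^{2m}|\nu|)$ has this property.*

*(d) Statement (b) fails for odd $d$. In that case there is a continuous $f$ with almost everywhere divergent Fourier series and*
$$\omega(f,\delta)_\infty=O\Big(\frac1{\log^m(1/\delta)\,\log\log\log(1/\delta)}\Big).$$

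The upper bound in Theorem 1 is new for all $d\ge3$, except when $p=2$ and $d$ is even. For example, triple series need exactly the same $L^p$ smoothness as double series, and their Weyl multiplier is $\log^2|\nu|$ rather than $\log^3|\nu|$. Theorem 2 and the sufficiency in (b) are new already for $d=2$.

We do not treat $p=1$. For $p=\infty$ and odd $d$ we determine the critical power but not the exact condition: by (a), $O(\log^{-m}(1/\delta)(\log\log(1/\delta))^{-\varepsilon})$ suffices for every $\varepsilon>0$, and (d) bounds the possible improvement.

**Method.** We write a partial sum as a sum over about $n^d$ scales, where $n\approx\log N$. The significant scales lie in a region cut out by monotone conditions on *pairs* of coordinates. Such a region has $O(n^m)$ corners, and we show that an average corner contributes $O(1)$. The region depends on the point $x$, so this requires a union bound over monotone chains of corners.

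Several ideas have classical antecedents. Sorting frequencies by the size of local coefficients goes back to Carleson [4]. The corner count resembles the bound for unions of orthants in [3]. Lemma 3 is in the spirit of the Loomis–Whitney inequality. The union bound is modelled on the first-moment bound for longest increasing subsequences.

## 2. A model operator

Let $M_j$ be the uncentred Hardy–Littlewood maximal operator in $x_j$. Let $\mathcal C_jf$ be the supremum of the moduli of the Fourier sums of $f$ in $x_j$ over all finite intervals of frequencies. We use two standard results.

* $M_j$ and $\mathcal C_j$ are bounded on $L^p$ for $1<p<\infty$ [4, 10].
* If $G>0$ is integrable on $\mathbb T$ and $MG\le CG$, then $G^{1-q}$ is an $A_q$ weight for $1<q<\infty$. Hence $M$ and all projections onto intervals of frequencies are bounded on $L^q(G^{1-q})$, with bounds depending only on $C$ and $q$ [6, 11].

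A *rectangle of scale* $k\in\mathbb N^d$ is a product of dyadic intervals of $\mathbb T$ of lengths $2^{-k_j}$. The one containing $x$ is $I_k(x)$.

A *box* is a product of finite intervals of $\mathbb N=\{1,2,\dots\}$. The length of a side is its cardinality. A *rod* is a box with at most one side of length greater than one. Its *top* is its largest point in the coordinatewise order.

A *staircase* in a box $Q=\prod Q_j$ is an upward closed subset of $Q$ whose indicator depends only on a specified pair of coordinates. For $d=1$ it is any upward closed subset. An *$R$-region* is a Boolean combination of at most $R$ staircases.

Fix a smooth $\varphi$ supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Put
$$\psi_k(u)=1_{u>0}\big(\varphi(2^{-k}u)-\varphi(2^{1-k}u)\big).$$
For finite $V\subset\mathbb N^d$ and $\xi\in\mathbb R^d$ define
$$T_{V,\xi}f(x)=\sum_{k\in V}\sum_\nu\hat f(\nu)e(\nu\cdot x)\prod_j\psi_{k_j}(\xi_j-\nu_j).$$
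Let $\mathcal T_Qf=\sup|T_{V,\xi}f|$, the supremum being over all $\xi$ and all $R$-regions $V\subset Q$.

**Theorem 4.** *Let $d\ge1$ and $1<p<\infty$. If all sides of $Q$ have length at most $n$, then $\|\mathcal T_Qf\|_p\le C_{d,p,R}\,n^m\|f\|_p$.*

The function $\sum_{k=a}^b\psi_k$ has total variation $O(1)$. Thus for $d=1$ we have $\mathcal T_Qf\lesssim\mathcal C_1f$, which proves that case. From now on $d\ge2$.

For integers $|u|\le2^{n-1}$ we have $\sum_{k=1}^n\psi_k(u)=1_{u>0}$. Let $\tilde f$ be the de la Vallée Poussin mean of $f$ that has the same coefficients on $[-N,N]^d$ and has spectrum in $[-2N,2N]^d$. Choose the least $n$ with $2^{n-1}\ge4N$. Taking $\xi_j\in\{n_j+1,-n_j\}$ gives
$$S_N^*f\le2^d\sup_\xi|T_{[1,n]^d,\xi}\tilde f|,\qquad\|\tilde f\|_p\le3^d\|f\|_p\quad(1\le p\le\infty).\tag{1}$$
So Theorem 4 implies the upper bound in Theorem 1.

### Pointwise estimates

Let $\|y\|$ be the distance from $y$ to $\mathbb Z$, and let $w_k(y)=2^k(1+2^k\|y\|)^{-3}$. For a vector $b$, let $w_b$ be the tensor product of the $w_{b_j}$. By Poisson summation, the kernel $K_{k,\xi}$ of the multiplier $\psi_k(\xi-\cdot)$ satisfies
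$$|K_{k,\xi}|+2^k|\partial_\xi K_{k,\xi}|\lesssim w_k.\tag{2}$$
If $g$ has spectrum in a product of intervals of lengths $2^{b_j}$, a smooth reproducing kernel gives
$$|g(y)|\lesssim(w_b*|g|)(x)\qquad\text{for }y\in I_b(x).\tag{3}$$
For a rod $\Lambda$ in direction $l$, (2) and the bounded variation noted above give
$$|T_{\Lambda,\xi}f|\lesssim\Big(\prod_{j\ne l}M_j\Big)\mathcal C_lf.\tag{4}$$

Through Section 6, $f\neq0$ is a bounded Borel function and $Q$ has sides of length at most $n$. Fix $1<p_0<\infty$. Implicit constants may depend on $d,R,p_0$.

Let $\mathcal M=\sum_jM_j$. Following Rubio de Francia (see [6]), put
$$G=\sum_{u\ge0}(2\|\mathcal M\|_{p_0\to p_0})^{-u}\mathcal M^u\Big(|f|+\sum_l\mathcal C_lf\Big).$$
Then $G>0$, and
$$\|G\|_{p_0}\lesssim\|f\|_{p_0},\qquad M_jG\lesssim G,\qquad|T_{\Lambda,\xi}f|\lesssim G\ \text{ for every rod }\Lambda.\tag{5}$$
The last two inequalities hold everywhere.

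If $d$ is odd, a *slice* is obtained by choosing one coordinate $z$ and fixing $x_z$. If $d$ is even, the only slice is $\mathbb T^d$. In both cases a slice is a copy of $\mathbb T^{2m}$. Rectangles, measures and convolutions in a slice refer to its $2m$ coordinates.

**Lemma 1.** *Let $B=\prod[a_j,b_j]$ be a box, let $\Delta_j\subset\mathbb R$ be intervals of lengths $2^{a_j}$, and put*
$$\Phi=\sup_{\xi\in\prod\Delta_j}|T_{B,\xi}f|.$$
*Let $I$ be a rectangle of scale $a$ in a slice, and let $t,\kappa>0$. Let $E$ be the union of the rectangles of scale $b$ in $I$ that contain a point where $G\le t$ and $\Phi>\kappa t$. Then $|E|\le C_q\kappa^{-q}|I|$ for every $q\ge2$.*

*Proof.* Assume $E\ne\emptyset$. By (5), $G$ is then integrable on the slice. Put
$$\chi_j(x_j)=(1+2^{a_j}\operatorname{dist}(x_j,I_j))^{-1},\qquad\chi=\prod\chi_j,\qquad\|g\|_*^q=\int|\chi g|^qG^{1-q},$$
with the product and the integral taken in the slice. Note that $|\chi_j(x)/\chi_j(y)-1|\le2^{a_j}\|x-y\|$.

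Let $H_j$ be convolution in $x_j$ with $\sum_{k=a_j}^{b_j}K_{k,\xi_j}$. By (2), each of the operators
$$\chi_jH_j\chi_j^{-1}-H_j,\qquad\chi_j(2^{a_j}\partial_{\xi_j}H_j)\chi_j^{-1},\qquad g\mapsto\chi_j\big(w_{b_j}*(\chi_j^{-1}g)\big)$$
is dominated by $CM_j$. Indeed, the kernels of the first two are $O\big(\sum_{k\ge a_j}2^{a_j-k}\,2^k(1+2^k\|x-y\|)^{-2}\big)$, and that of the third is $O\big(2^{b_j}(1+2^{b_j}\|x-y\|)^{-2}\big)$.

The weighted estimates on lines now show that $H_j$, $2^{a_j}\partial_{\xi_j}H_j$ and convolution with $w_{b_j}$ are bounded for $\|\cdot\|_*$, for each coordinate $j$ of the slice. If $d$ is odd, we apply the factor in the coordinate $z$ first and use
$$|H_zf|+2^{a_z}|\partial_{\xi_z}H_zf|\lesssim G.$$

Apply the inequality $\sup_\Delta|\phi|\le|\Delta|^{-1}\int_\Delta(|\phi|+|\Delta||\phi'|)$ in each $\xi_j$, and then Minkowski's inequality. This gives
$$\|w_b*\Phi\|_*^q\lesssim\|G\|_*^q=\int\chi^qG\lesssim t|I|,$$
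where the last step uses (5) at a point of $I$ with $G\le t$.

On each rectangle $I'$ making up $E$, (3) gives $w_b*\Phi\gtrsim\kappa t$. Also, (5) and Jensen's inequality give $\int_{I'}G^{1-q}\gtrsim t^{1-q}|I'|$. Hence $\kappa^qt|E|\lesssim t|I|$. ∎

## 3. The geometry of staircases

Let $\Sigma$ be a staircase with pair $\{i,j\}$. There are a strictly increasing $\theta$ on $Q_i$ and a strictly decreasing $\theta'$ on $Q_j$, with integer values in $[0,2n)$, such that
$$\Sigma=\{k:\theta(k_i)>\theta'(k_j)\}.$$
To see this, number the columns $u=0,1,\dots$ from the left and the rows $v=0,1,\dots$ from the top. Then $\Sigma=\{v<c(u)\}$ with $c$ nondecreasing. Take $\theta=u+c(u)$ and $\theta'=v+\#\{u':c(u')\le v\}$.

The letter $\ell$ always denotes a power of two. The *$\ell$-band* of $\Sigma$ is
$$\{k\in Q:\lfloor\theta(k_i)/\ell\rfloor=\lfloor\theta'(k_j)/\ell\rfloor\}.$$
It is the difference of the two staircases obtained by replacing $=$ with $\ge$ and with $>$.

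Call a family $\mathcal S$ of at most $R+2d^2$ staircases *admissible* if every pair of coordinates occurs in it. A *matching* $\pi$ consists of $m$ members of $\mathcal S$ with disjoint pairs. If $d$ is odd, it leaves one coordinate $z=z(\pi)$ unmatched.

Let $Z_\ell^\pi$ be the intersection of the $\ell$-bands of the members of $\pi$, and put $Z_\ell=\bigcup_\pi Z_\ell^\pi$. The sets $Z_\ell$ increase with $\ell$, and $Z_\ell=Q$ for $\ell\ge2n$. Order the matchings and put
$$P_\pi=Z^\pi_\ell\setminus\bigcup_{\pi'<\pi}Z_\ell^{\pi'}.$$
These sets are $O(1)$-regions, and they partition $Z_\ell$.

Let $h=\lceil2n/\ell\rceil$. Prescribing the common value of the two integer parts for each member of $\pi$ splits $Z_\ell^\pi$ into boxes indexed by $\{0,\dots,h-1\}^m$. We call the nonempty ones *blocks*. Their matched sides have length at most $\ell$, and their unmatched side is $Q_z$.

A *diagonal* is the set of blocks whose indices lie on a line parallel to $(1,\dots,1)$. For each $\pi$ there are at most $mh^{m-1}$ diagonals, each containing at most $h$ blocks. **In every matched coordinate, the sides of the blocks of a diagonal are disjoint and monotonically ordered.**

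For $k\in Z_\ell^\pi$, let $B_\pi(k)$ be the box of all $k'\ge k$ in the block containing $k$.

**Lemma 2.** *Let $W$ be a Boolean combination of members of an admissible family $\mathcal S$.*

*(a) $W\cap Z_\ell$ is a disjoint union of $O(n^m\ell^m)$ rods.*

*(b) For $2\le\ell<4n$ there are sets of "corners" $\mathcal K_\pi\subset Z_\ell^\pi$ such that*
$$1_{W\cap Z_\ell\setminus Z_{\ell/2}}=\sum_\pi\sum_{k\in\mathcal K_\pi}c_\pi(k)1_{B_\pi(k)},\qquad|c_\pi(k)|\le2^d,\qquad\#\mathcal K_\pi\lesssim n^m/\ell.$$
*Every corner is $\ge$ some point of $W$. If $d$ is odd, $\mathcal K_\pi$ splits into $O(1)$ types, on each of which $k_z$ is a fixed monotone (possibly constant) function of one matched coordinate.*

For even $d$ we regard all of $\mathcal K_\pi$ as one type. In either case a block contains $O(\ell^{2m})$ points of $\mathcal K_\pi$.

*Proof.* (a) On $Z_\ell^\pi$ the matched coordinates take at most $(n\ell)^m$ values. The $O(1)$-region $W\cap P_\pi$ meets each coordinate line in $O(1)$ intervals.

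(b) Fix $\pi$. For a block $B$, let $P=B\cap W\cap P_\pi\setminus Z_{\ell/2}$ and
$$c_\pi(k)=\sum_{\delta\in\{0,1\}^d}(-1)^{|\delta|}1_P(k-\delta),\qquad k\in B.$$
Let $\mathcal K_\pi$ be the set where $c_\pi\ne0$. Telescoping gives the stated identity, and each corner is $\ge$ a point of $P\subset W$.

Call $v\in Q_j$ *rare* if $v=\min Q_j$, or if $\lfloor2\vartheta(v)/\ell\rfloor\ne\lfloor2\vartheta(v-1)/\ell\rfloor$ for one of the functions $\vartheta=\theta,\theta'$ that the members of $\mathcal S$ define on $Q_j$. There are $O(n/\ell)$ rare values.

Let $k\in B$ be a corner and $j$ a coordinate. There are two cases.

1. *$k_j$ is the lower endpoint of $B_j$.* Then $k_j$ is rare. If $j=z$, it is a constant. Otherwise it is determined by $k_i$, where $i$ is matched to $j$, and we draw an arrow $j\to i$.
2. *$k_j$ is not the lower endpoint.* Since $c_\pi(k)\ne0$, there are two points $k-\delta$, differing only in coordinate $j$, exactly one of which lies in $P$. Both lie in $B$. So they are separated by a staircase $\Sigma$, with some pair $\{i,j\}$, which either belongs to $\mathcal S$ or bounds an $\ell$-band or an $\ell/2$-band. Write $\Sigma=\{k:k_j\ge\tau(k_i)\}$ with $\tau$ nonincreasing. Then $k_j=\tau(k_i)$ or $k_j=\tau(k_i-1)$. We draw an arrow $j\to i$.

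The arrows and the functions attached to them can be chosen in $O(1)$ ways. This proves the assertion about types. Fix one such choice.

Every vertex has at most one outgoing arrow, and there are no loops. The cycles are therefore disjoint, and there are at most $m$ of them. Following the arrows shows that $k$ is determined by its value at one arbitrarily chosen vertex of each cycle. If there are fewer than $m$ cycles, this gives at most $n^{m-1}\le4n^m/\ell$ corners. If there are $m$ cycles, the corners with a rare value at some cycle vertex number $O(n^m/\ell)$.

It remains to exclude a corner with $m$ cycles and no rare value on them. Choose an arrow $j\to i$ in each cycle. Since $k_j$ is not rare, the arrow comes from case 2 with $\Sigma\in\mathcal S$. Let $\vartheta_i,\vartheta_j$ be the two functions of $\Sigma$. One of $\vartheta_i(k_i),\vartheta_i(k_i-1)$ lies between $\vartheta_j(k_j)$ and $\vartheta_j(k_j-1)$. Since neither $k_i$ nor $k_j$ is rare, all four numbers have the same integer part after division by $\ell/2$.

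Thus every $k-\delta\in Q$ lies in the $\ell/2$-band of $\Sigma$. The $m$ staircases obtained in this way form a matching, so all these points lie in $Z_{\ell/2}$. Then $c_\pi(k)=0$, a contradiction. ∎

## 4. Large frequencies and their ranks

Fix $\lambda>0$. Let $1\le i\le d$, and let $\Delta\subset\mathbb R$ be a dyadic interval of length $2^a$ with $a\in Q_i$. Define $\Omega^i_\Delta$ as the union of the rectangles $I_k(y)$ for which there are a rod $\Lambda\subset Q$ with top $k$ and a frequency $\eta\in\mathbb R^d$ satisfying
$$k_i\le a,\qquad\eta_i\in\Delta,\qquad|T_{\Lambda,\eta}f(y)|>\lambda.$$
These sets increase with $\Delta$. Let $\Omega$ be the union of all of them.

Let $f_\Delta$ be the projection of $f$ onto the frequencies $\nu_i\in3\Delta$. In the definition above, $T_{\Lambda,\eta}f=T_{\Lambda,\eta}f_\Delta$. By (3) and (4), we have $\sum_l(M_1\cdots M_d)^2\mathcal C_lf_\Delta\gtrsim\lambda$ on $\Omega_\Delta^i$. The $L^2$ bounds and Parseval's identity give
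$$\sum_{|\Delta|=2^a}|\Omega_\Delta^i|\lesssim\lambda^{-2}\|f\|_2^2,\qquad|\Omega|\lesssim\lambda^{-2}\|f\|_2^2.\tag{6}$$
The second bound follows from the first with $a=\max Q_i$.

Let $\Delta_a(u)$ be the dyadic interval of length $2^a$ containing $u$. Let $J_{j,b}(x)\subset\mathbb T^d$ be the dyadic segment of length $2^{-b}$ through $x$ in direction $j$. Define
$$U_\lambda(x,\xi)=\big\{k\in Q:\ J_{j,k_j}(x)\subset\Omega^i_{\Delta_{k_i}(\xi_i)}\text{ for all }i,j\big\}.$$
This is an intersection of $d^2$ staircases, among which every pair of coordinates occurs. It grows as $\lambda$ decreases. By construction,
$$|T_{\Lambda,\xi}f(x)|\le\lambda\quad\text{if the top of the rod }\Lambda\subset Q\text{ is not in }U_\lambda(x,\xi).\tag{7}$$

We used segments rather than rectangles so that each condition involves only two coordinates. The next lemma recovers the rectangles.

**Lemma 3.** *There is $c=c(d)>0$ with the following property. Let $O\subset\mathbb T^d$ be a finite union of dyadic rectangles, and let $0<\eta\le\frac12$. For $x\in O$, let $I^O(x)=\prod_jI_j^O(x)$ be the rectangle spanned by the $d$ maximal dyadic coordinate segments through $x$ that lie in $O$. Then there is a set $O^*$ with $|O^*|\le\eta^{-c}|O|$ such that $I^O(x)\subset O^*$ for all $x\in O$ outside a set of measure at most $\eta|O|$.*

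*Proof.* All sets below are unions of cells of one fine dyadic grid. For $d=1$ take $O^*=O$. For the induction step, call the last direction vertical, and partition $O$ into maximal vertical dyadic segments $S$. Put $\varepsilon=\eta/(2d)$.

For each $j<d$, discard those $x\in S$ for which the proportion of $x'\in S$ with $|I_j^O(x')|\ge|I_j^O(x)|$ is less than $\varepsilon$. This removes at most an $\varepsilon$-proportion of $S$ for each $j$, hence measure at most $\eta|O|/2$ in all.

Let $O'$ be the union of the vertical dyadic segments on which $O$ has density at least $\varepsilon$. Then $|O'|\le|O|/\varepsilon$. If $x\in S$ was not discarded, then for each $j<d$ the two-dimensional rectangle through $x$ spanned by $I_j^O(x)$ and $S$ lies in $O'$.

Apply the induction hypothesis to every horizontal section of $O'$, with parameter $\eta'=\eta\varepsilon/4$. We obtain a set $O''$ with $|O''|\le(\eta')^{-c(d-1)}|O'|$, and an exceptional set $X$ with $|X|\le\eta|O|/4$. Discard all segments $S$ more than half of which lies in $X$. Their union has measure at most $\eta|O|/2$.

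For a remaining $x\in S$, the product $\prod_{j<d}I^O_j(x)$ lies in the horizontal section of $O''$ for at least half of the heights in $S$. So $I^O(x)$ lies in the union $O^*$ of the vertical dyadic segments on which $O''$ has density at least $\frac12$. Finally, $|O^*|\le2|O''|\le\eta^{-c(d)}|O|$ for a suitable $c(d)$. ∎

**Lemma 4.** *There is $\gamma=\gamma(d)>0$ such that the following objects exist for every $i$ and every $a\in Q_i$:*

* *for each dyadic rectangle $I$, a list $\Delta(i,a,I,r)$, $r=1,2,\dots$, of dyadic intervals of length $2^a$;*
* *a function $r_{i,a}:\mathbb T^d\to[0,\infty]$ with $\int r_{i,a}^\gamma\lesssim\lambda^{-2}\|f\|_2^2$.*

*They have this property. Suppose $k\in U_\lambda(x,\xi)$, $k_i=a$ and $r_{i,a}(x)<\infty$. Define $\sigma\le k$ by*
$$\sigma_j=\min\{b\in Q_j:J_{j,b}(x)\subset\Omega^i_{\Delta_a(\xi_i)}\}.\tag{8}$$
*Then $\Delta_a(\xi_i)=\Delta(i,a,I_\sigma(x),r)$ for some "rank" $r\le r_{i,a}(x)$.*

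*Proof.* For $s\ge1$ and $|\Delta|=2^a$, apply Lemma 3 to $\Omega^i_\Delta$ with $\eta=2^{-s}$, and call the resulting set $O^*_{\Delta,s}$. Let $X_s$ be the union of the exceptional sets and of the set where $\sum_\Delta1_{O^*_{\Delta,s}}>2^{(c+1)s}$. By (6) and Markov's inequality, $|X_s|\lesssim2^{-s}\lambda^{-2}\|f\|_2^2$.

Given $I$, consider the families $\{\Delta:I\subset O^*_{\Delta,s}\}$ for $s=1,2,\dots$. Concatenate those having at most $2^{(c+1)s}$ members. If the resulting list is finite, extend it arbitrarily.

For $x\in\Omega$, let $s$ be least with $x\notin X_s$, and put $r_{i,a}(x)=2^{(c+1)s+1}$, or $\infty$ if there is no such $s$. Off $\Omega$ put $r_{i,a}=0$. The integral bound holds with $\gamma=1/(2c+2)$.

In the situation of the lemma, $x\in\Omega$ and $I_\sigma(x)\subset O^*_{\Delta_a(\xi_i),s}$ for this $s$. The $s$-th family for $I_\sigma(x)$ has at most $2^{(c+1)s}$ members, because $x\notin X_s$. So $\Delta_a(\xi_i)$ occurs within the first $r_{i,a}(x)$ places. ∎

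## 5. Chains of corners

**Lemma 5.** *Let $\prod_j[a_j^u,b_j^u]\subset\mathbb N^D$, $1\le u\le L$, be boxes whose sides are pairwise disjoint in each coordinate, and let $0<\varepsilon\le1$. Let $E_u\subset\mathbb T^D$ be a union of rectangles of scale $b^u$ that has density at most $\varepsilon^D$ in every rectangle of scale $a^u$. Then, for every finite union $O$ of dyadic rectangles,*
$$\Big|\Big\{x\in\bigcap_uE_u:\ J_{j,a_j^u}(x)\subset O\text{ for all }j,u\Big\}\Big|\le D(2\varepsilon^{1/D})^L|O|.$$

*Proof.* Fix $u$ and put $E^0=E_u$. For $j=1,\dots,D$, let $E^j$ be the union of the segments $J_{j,a_j^u}$ on which $E^{j-1}$ has density greater than $\varepsilon$. By Markov's inequality, $E^j$ has density strictly less than $\varepsilon^{D-j}$ in every rectangle of scale $a^u$. The set $E^D$ is a union of such rectangles, so it is empty.

Hence $E_u\subset\bigcup_jE_{u,j}$, where $E_{u,j}=E^{j-1}\setminus E^j$. Each $E_{u,j}$ is a union of rectangles of scale $b^u$, and it has density at most $\varepsilon$ on every segment $J_{j,a_j^u}$.

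A point of $\bigcap_u E_u$ lies in $\bigcap_{u\in S}E_{u,j}$ for some $j$ and some $S$ with $\#S\ge L/D$. The intervals $[a_j^u,b_j^u]$ are disjoint. Conditioning successively in the variable $x_j$, we see that this intersection has density at most $\varepsilon^{\#S}$ on every segment $J_{j,a}$, where $a=\min_{u\in S}a_j^u$. Integrate over those segments that lie in $O$, and sum over the at most $D2^L$ choices of $(j,S)$. ∎

The next proposition is the main estimate.

**Proposition 6.** *Let $\lambda,t>0$, $A\ge1$ and $\ell\ge2$. There is a set $X$ with*
$$|X|\lesssim_A\ell^{-A}\lambda^{-2}\|f\|_2^2$$
*such that, whenever $x\notin X$ and $G(x)\le t$,*
$$|T_{W\cap Z_\ell\setminus Z_{\ell/2},\,\xi}f(x)|\lesssim n^m\ell^{-1/2}t.\tag{9}$$
*This holds simultaneously for all $\xi$, all admissible $\mathcal S$, and all Boolean combinations $W$ of members of $\mathcal S$ with $W\subset U_\lambda(x,\xi)$.*

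*Proof.* If $\ell\ge4n$, the set of scales in (9) is empty. If $\ell$ is at most a constant depending on $A$, take $X=\Omega$, since $U_\lambda(x,\xi)$ is empty for $x\notin\Omega$. So assume that $\ell<4n$ is large. Put
$$L=\lceil n\ell^{-2d-1}\rceil,\qquad X_0=\Big\{\sum_i\sum_{a\in Q_i}r_{i,a}^\gamma>\ell^An\Big\}.$$
By Lemma 4, $|X_0|\lesssim\ell^{-A}\lambda^{-2}\|f\|_2^2$. Let $x\notin X_0$ with $G(x)\le t$.

*Step 1: reduction to a chain.* Apply Lemma 2(b). All corners lie in $U_\lambda(x,\xi)$, since this set is upward closed. Call $k\in\mathcal K_\pi$ *bad* if
$$|T_{B_\pi(k),\xi}f(x)|>\ell^{1/2}t.$$
The other corners contribute $O(n^m\ell^{-1/2}t)$ in total.

Suppose that no diagonal has $L$ distinct blocks containing bad corners of the same type. Then the number of bad corners is
$$\lesssim n^{m-1}(L-1)\ell^{d}\le n^m\ell^{-d-1}.$$
Each $B_\pi(k)$ is a union of at most $\ell^d$ disjoint rods. By (5), the bad corners contribute $O(n^m\ell^{-1}t)$, and (9) follows.

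It remains to cover, by a small set, those $x$ for which some $\xi,\mathcal S,W$ produce bad corners $a^1,\dots,a^L$ of one type in distinct blocks of a diagonal. We number them in their order along the diagonal.

*Step 2: coding the chain.* Write $B^u=B_\pi(a^u)=\prod_j[a_j^u,b_j^u]$. For each $u$ and $i$, Lemma 4 gives a point $\sigma^{u,i}\le a^u$ and a least rank $r^{u,i}$. The *code* of the chain consists of all the $a^u,b^u,\sigma^{u,i},r^{u,i}$, together with the coordinate $z$ when $d$ is odd. We claim that at most $\ell^{\beta L}$ codes can occur, where $\beta=\beta(d,A)$.

Every coordinate of $a^u$ and of $b^u$ is monotone in $u$. For matched coordinates this is the property of diagonals, and for $a_z^u$ it follows from the common type. By (8), $\sigma_j^{u,i}$ is a nonincreasing function of $a_i^u$, so it too is monotone in $u$. Each of these $2d+d^2$ sequences can therefore be chosen in at most
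$$2\binom{n+L}{L}\le(Cn/L)^L\le(C\ell^{2d+1})^L$$
ways.

For fixed $i$, equal values of $a_i^u$ have equal ranks. So we need one rank for each distinct value. Since $x\notin X_0$, the inequality of arithmetic and geometric means bounds the product of these ranks by
$$\Pi=(1+\ell^An/L)^{L/\gamma}.$$
For each $L'\le L$, there are at most $\Pi^2(\sum_{r\ge1} r^{-2})^L$ tuples of $L'$ positive integers with product at most $\Pi$. The claim follows.

*Step 3: the measure attached to one code.* Fix a code. To every rectangle $I\subset\mathbb T^d$ of scale $a^u$ it assigns the frequency intervals
$$\Delta(i,a_i^u,I^{(i)},r^{u,i}),\qquad i=1,\dots,d,$$
where $I^{(i)}$ is the rectangle of scale $\sigma^{u,i}$ containing $I$. These intervals depend only on the code, $u$ and $I$.

Work in one slice, and put $D=2m$. In each rectangle of scale $a^u$, apply Lemma 1 to $B^u$ and these intervals, with $\kappa=\ell^{1/2}$. Let $E_u$ be the union of the resulting sets. It satisfies the hypothesis of Lemma 5 with $\varepsilon^D=C_q\ell^{-q/2}$.

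If $x$ has a chain with this code, its frequency $\xi$ lies in the product of the intervals assigned to $I_{a^u}(x)$, by Lemma 4. Since the corners are bad, $x\in\bigcap_uE_u$. Also $J_{j,a_j^u}(x)\subset\Omega$, because $a^u\in U_\lambda(x,\xi)$. Apply Lemma 5, and integrate in $x_z$ if $d$ is odd. All such $x$ lie in a set of measure at most
$$D\big(C_q'\ell^{-q/(2D^2)}\big)^L|\Omega|.$$

Choose $q=2D^2(\beta+A+1)$ and sum over the codes. The total is at most $D(C_q'\ell^{-A-1})^L|\Omega|\le D\ell^{-A}|\Omega|$, since $\ell$ is large. Let $X$ be the union of these sets and $X_0$, and use (6). ∎

## 6. Proof of Theorem 4

Let $|f|\le1_F$, $t>0$ and $0<\varepsilon<\frac12$. Put $K=\max(t,1/t)$. For $s\ge0$, let $\lambda_s=2^{-s}t$, and let $\ell_s$ be the least power of two with $\ell_s^m\ge(2^sK)^\varepsilon$.

Let $X$ be the union of the sets of Proposition 6 for $\lambda=\lambda_s$ and $\ell>\ell_s$, over all $s\geq 0$, with $A=m(p_0+3)/\varepsilon$. Then
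$$|X|\lesssim\sum_s(2^sK)^{-p_0-3}4^st^{-2}|F|\lesssim t^{-p_0}|F|.$$
By (5), also $|\{G>t\}|\lesssim t^{-p_0}|F|$.

Fix $x\notin X$ with $G(x)\le t$, a frequency $\xi$, and an $R$-region $V$. Write $U_s=U_{\lambda_s}(x,\xi)$ and $U_{-1}=\emptyset$, and put
$$W_s=V\cap U_s\setminus U_{s-1}.$$
By (7), the scales outside $\bigcup_s U_s$ contribute zero. For each $s$ we use the admissible family of staircases defining $V$, $U_s$ and $U_{s-1}$.

Every rod in $W_s$ contributes $O(2^{-s}t)$. This follows from (7) if $s\ge1$ and from (5) if $s=0$. Apply Lemma 2(a) to $W_s\cap Z_{\ell_s}$, and Proposition 6 to the layers with $\ell>\ell_s$. We obtain
$$|T_{V,\xi}f(x)|\lesssim\sum_{s\ge0}n^m\big(\ell_s^m2^{-s}+\ell_s^{-1/2}\big)t\lesssim_\varepsilon n^mK^\varepsilon t.$$
Therefore, for every $1<p_0<\infty$,
$$|\{\mathcal T_Qf>Cn^mK^\varepsilon t\}|\lesssim t^{-p_0}|F|.$$

Given $p$, choose $\varepsilon$ with $p(1-\varepsilon)>1$. For $\alpha\ge1$, take $t=\alpha^{1/(1+\varepsilon)}$ and $p_0=p(1+\varepsilon)$. For $0<\alpha<1$, take $t=\alpha^{1/(1-\varepsilon)}$ and $p_0=p(1-\varepsilon)$. In both cases
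$$|\{\mathcal T_Qf>Cn^m\alpha\}|\lesssim\alpha^{-p}|F|.$$
So $n^{-m}\mathcal T_Q$ is of restricted weak type $(p,p)$ for every $1<p<\infty$, uniformly in $Q$. The Stein–Weiss form of the Marcinkiewicz interpolation theorem gives Theorem 4. ∎

## 7. Proof of Theorem 2

Let $d=2m$, $|f|\le1$ and $Q=[1,n]^d$, with $n$ large. By (1), it suffices to show that $\sup_\xi|T_{Q,\xi}f|\lesssim n^m$ outside a set of measure $O(n^{-1/2})$. Choose $\sqrt n\le\ell<2\sqrt n$, so that $h=\lceil 2n/\ell\rceil\approx\sqrt n$.

*Step 1: reduction to blocks.* Take $\lambda=n^{-d}$, $t=n^{1/4}$, $p_0=2$ and $A=4d+1$. Let $\mathcal S$ be the family defining $U=U_\lambda(x,\xi)$.

By (7), the scales in $Q\setminus(U\cup Z_\ell)$ contribute at most $1$. Summing Proposition 6 over the powers of two larger than $\ell$ shows that $U\setminus Z_\ell$ contributes $O(n^m)$. This holds for all $\xi$, outside a set of $x$ of measure $O(n^{-1/2})$.

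The set $Z_\ell$ is partitioned by the $O(1)$-regions $P_\pi$, each of which is covered by $O(h^{m-1})$ diagonals. It therefore suffices to find a set of measure $O(1/h)$ outside which
$$\sum_{B\in\mathcal D}\mathcal T_Bf(x)\lesssim h\ell^m\tag{10}$$
for every diagonal $\mathcal D$ of every admissible family. Here $R$ depends only on $d$.

*Step 2: a local moment bound.* Let $1\le\mu\le\ell$. Let $B=\prod[a_j,b_j]$ have all sides of length at most $3\ell$, and one side, say the first, of length at most $4\ell/\mu$. Put $Y_B(x)=\sup_{I_b(x)}\mathcal T_Bf$. We claim that, for every rectangle $I$ of scale $a$ and every $q\ge2$,
$$\Big(\frac1{|I|}\int_IY_B^q\Big)^{1/q}\lesssim_q\frac{\ell^m}\mu.\tag{11}$$

By (3), $Y_B\lesssim w_b*\mathcal T_Bf$. By Minkowski's inequality and translation invariance, it is enough to prove (11) with $\mathcal T_Bf$ in place of $Y_B$.

Write $f=\sum_{\mathcal J\subset\{2,\dots,d\}}f_{\mathcal J}$, where $f_{\mathcal J}$ is the restriction of $f$ to the set on which, for $j\ge2$, we have $y_j\in3I_j$ exactly when $j\in\mathcal J$. For $x\in I$, bound the kernels in the coordinates outside $\mathcal J$ by their absolute values, using (2). The first coordinate has total mass $O(\ell/\mu)$. Each other coordinate outside $\mathcal J$ has total mass
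$$\lesssim\sum_{k\ge a_j}\int_{\|y\|\ge2^{-a_j}}w_k\lesssim1.$$

A section of an $R$-region is an $R$-region. So in the remaining coordinates we may apply Theorem 4 in dimension $\#\mathcal J\le2m-1$, to a function bounded by $1$ and supported in $\prod_{j\in\mathcal J}3I_j$. (If $\mathcal J$ is empty, we just use $|f|\le1$.) This costs $O(\ell^{m-1})$, and Minkowski's inequality gives (11).

*Step 3: the union bound.* For a power of two $\mu\le\ell$, say that a block has *class* $\mu$ if its shortest side has length in $[\ell/\mu,2\ell/\mu)$. Partition $\mathbb N$ into consecutive intervals of length $\ell/\mu$. Enlarge each block $B$ of class $\mu$ to the least box $\tilde B$ whose sides are unions of these intervals.

Then (11) applies to $\tilde B$. Moreover $\mathcal T_Bf\le Y_{\tilde B}$, if $Y_{\tilde B}$ is defined with $R+2d$ in place of $R$. If we keep every third block from any collection of blocks of class $\mu$ on a diagonal, the enlarged boxes have disjoint, monotonically ordered sides in every coordinate.

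For $s\ge0$ put $L=\lceil4^{-s}h\rceil$. The endpoints of the enlarged boxes take $O(\mu h)$ possible values. Hence there are at most $(C\mu4^s)^{2dL}$ such ordered chains of length $L$. By (11), the set
$$\{Y_{\tilde B}>C_02^s\mu^{-1/2}\ell^m\}$$
has density at most $C_q(C_02^s\mu^{1/2})^{-q}$ in each rectangle whose scale is the lowest point of $\tilde B$.

Apply Lemma 5 with $O=\mathbb T^d$. Take $q=d^2(4d+2)$, and then take $C_0$ large. The points lying in all $L$ of these sets, for some chain, have total measure at most
$$d(2\cdot4^s\mu)^{-L}\le d\,\mu^{-1}4^{-s}2^{-4^{-s}h}.$$
The sum of this over $\mu$ and $s$ is $O(1/h)$.

Outside these sets, every diagonal has at most $3(L-1)\le3\cdot4^{-s}h$ blocks of class $\mu$ with $\mathcal T_Bf(x)>C_02^s\mu^{-1/2}\ell^m$. Consequently
$$\sum_{B\in\mathcal D}\mathcal T_Bf(x)\lesssim\sum_\mu\mu^{-1/2}\ell^m\Big(h+\sum_{s\ge0}2^s4^{-s}h\Big)\lesssim h\ell^m.$$
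This proves (10) and Theorem 2. ∎

## 8. Convergence

As in [12], we use the doubly exponential sequence $N_s=2^{2^s}$. Put
$$\varepsilon_s=2^{ms}\omega(1/N_s).$$
Since $\omega$ is monotone, the condition in Theorem 3(a) is equivalent to $\sum\varepsilon_s^p<\infty$, and the condition in (b) is equivalent to $\varepsilon_s\to0$.

Let $f\in H_p^\omega$. By Jackson's theorem there are $g_s$ with $\|g_s\|_p\lesssim\omega(1/N_s)$ such that $f-g_s$ is a polynomial of degree at most $N_s$ in each variable. Let $S^*_{\mathcal J,N}$ be the operator $S_N^*$ acting in the variables of $\mathcal J$ only, with $S^*_{\emptyset,N}g=|g|$. Put
$$\Gamma_s=\sum_{\mathcal J\subset\{1,\dots,d\}}S^*_{\mathcal J,N_{s+1}}g_s.$$

Given $\mathbf n$, relabel the coordinates so that $n_1\le\dots\le n_d$. Writing $S^{(j)}$ for partial sums in $x_j$, we have
$$S_{\mathbf n}f-f=\sum_{j=1}^dS^{(1)}_{n_1}\cdots S^{(j-1)}_{n_{j-1}}\big(S^{(j)}_{n_j}f-f\big).$$
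If $N_s\le n_j<N_{s+1}$, we may replace $f$ by $g_s$ in the $j$-th term, which is therefore at most $\Gamma_s$ in modulus. So it suffices to prove that $\Gamma_s\to0$ almost everywhere.

For (a), Theorem 1 and the Carleson–Hunt theorem give $\|\Gamma_s\|_p\lesssim\varepsilon_s$. Hence $\sum\Gamma_s^p<\infty$ almost everywhere.

For (c), take $g_s=f-S_{(N_s,\dots,N_s)}f$. Then
$$\sum_s\|\Gamma_s\|_2^2\lesssim\sum_s4^{ms}\|g_s\|_2^2\lesssim\sum_\nu|\hat f(\nu)|^2\log^{2m}(2+|\nu|).$$

For (b), the terms of $\Gamma_s$ with $\#\mathcal J<d$ have $L^2$ norm $O(2^{-s}\varepsilon_s)$. Apply Theorem 2 to the remaining term. This gives $|\{\Gamma_s>C\varepsilon_s\}|\lesssim2^{-s/2}$, and the Borel–Cantelli lemma finishes the proof.

## 9. Sharpness

We use a discrete, localized form of Fefferman's example [5], and take products over pairs of variables; compare [1, 2, 13].

### The building block

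Let
$$F_N(x)=\frac1N\sum_{|u|<N}\Big(1-\frac{|u|}N\Big)e(ux).$$
Then $F_N\ge0$ and $\sum_{v=0}^{N-1}F_N(x-v/N)=1$. For large $N$ and $N^{-1/2}\le\rho\le\frac12$, put
$$\phi_\rho(x,y)=\sum_{0\le v<\rho N}F_N(x-v/N)e(vy).$$
Thus $\|\phi_\rho\|_\infty\le1$ and $\|\phi_\rho\|_1\le2\rho$.

For an integer $0\le a\le N/2$ and for $0<t\le\frac12$, summation by parts gives
$$\frac1N\sum_{-N<u\le a}\Big(1-\frac{|u|}N\Big)e(ut)=\Big(1-\frac aN\Big)\frac{e(at)}{2\pi iNt}+O\Big(\frac1N+\frac1{(Nt)^2}\Big).$$
Let $\rho/2\le x\le\rho$ and $0\le y\le\frac12$. Take $a=\lfloor Ny\rfloor$ and $b=\lfloor Nx\rfloor-1$. For $t=x-v/N$ we have $e(at+vy)=e(Nxy)(1+O(t))$. So the Fourier sum of $\phi_\rho$ over the frequencies $u\le a$, $v\le b$ equals
$$\Big(1-\frac aN\Big)\frac{e(Nxy)}{2\pi i}\sum_{v=0}^b\frac1{Nx-v}+O(1).$$
Its modulus is $\gtrsim\log N$.

Now put
$$H_{N,\rho}(x)=e\Big(2N\sum_{j=1}^dx_j\Big)\,\phi_\rho(x_1,x_2)\prod_{j=2}^m\phi_{1/2}(x_{2j-1},x_{2j}).$$
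This polynomial has spectrum in $(N,3N)^d$, and $\|H_{N,\rho}\|_p\lesssim\rho^{1/p}$ for $1\le p\le\infty$. At each point of a set of measure $\gtrsim\rho$, its Fourier sum over some product of intervals in $(N,3N)^d$ has modulus $\gtrsim(\log N)^m$. Such a sum is an alternating sum of $2^d$ partial sums with indices in $[N,3N]^d$. Taking $\rho=\frac12$ proves the lower bound in Theorem 1.

### Divergent series

Let $S$ be a set of sufficiently large integers. Suppose that $s^{-2}\le\rho_s\le\frac12$ for $s\in S$, and that $\sum_{s\in S}\rho_s=\infty$. Consider the uniformly convergent series
$$f(x)=\sum_{s\in S}2^{-ms}H_{N_s,\rho_s}(x-\tau_s).\tag{12}$$
Choose the $\tau_s$ independently and uniformly at random. By the second Borel–Cantelli lemma and Fubini's theorem, there is a choice for which almost every $x$ lies in infinitely many of the translated sets above.

The spectra of the terms lie in the disjoint cubes $(N_s,3N_s)^d$. At almost every $x$ there are therefore alternating sums of $2^d$ partial sums of $f$, with all indices tending to infinity, that stay bounded away from zero. So the Fourier series diverges almost everywhere.

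Put $\alpha_s=2^{-ms}\rho_s^{1/p}$. Suppose that $\alpha_s\lesssim\omega(1/N_s)$, and that every tail of $\sum_{s\in S}\alpha_s$ is bounded by a fixed multiple of its first term. Since $2^{-ms}s^{-2}\le\alpha_s\le1$, every initial part of $\sum_{s\in S}\alpha_sN_s$ is bounded by a fixed multiple of its last term. Also $N\delta\,\omega(1/N)\le2\omega(\delta)$ for $\delta\le1/N$. Bernstein's inequality then gives
$$\omega(f,\delta)_p\lesssim\sum_{s\in S}\alpha_s\min(1,N_s\delta)\lesssim\omega(\delta).\tag{13}$$

**Necessity in (a).** Suppose $\sum\varepsilon_s^p=\infty$, and put $\rho_s=\min(\varepsilon_s^p,\frac12)$. Then $\sum\rho_s=\infty$, and $\alpha_s=\min(\omega(1/N_s),2^{-ms-1/p})$ decreases to zero. Group the indices according to the value of $\lfloor\log_2\alpha_s\rfloor$, and keep only the last index of each group. Since $\rho_s=2^{mps}\alpha_s^p$, the sum of $\rho_s$ over a group is at most a constant times its last term. So the sum over the kept indices still diverges, and the kept $\alpha_s$ satisfy the tail condition. Discard the indices with $\rho_s<s^{-2}$ and finitely many small indices, and apply (12) and (13).

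**Necessity in (b).** Take an infinite set $S$ on which $\varepsilon_s\ge c>0$, and take $\rho_s=\frac12$. Apply (12) and (13) with $p=\infty$.

**Sharpness in (c).** Let $0\le w(\nu)=o(\log^{2m}|\nu|)$. Take $\rho_s=\frac12$, and take an infinite $S$ so sparse that
$$\sum_{s\in S}4^{-ms}\max_{\nu\in(N_s,3N_s)^d}w(\nu)<\infty.$$
Then the function (12) satisfies $\sum|\hat f(\nu)|^2w(\nu)<\infty$.

**Proof of (d).** For odd $d$, the polynomial $H_{N,1/2}$ depends on $x_d$ only through the factor $e(2Nx_d)$. The Fejér polynomials $q_s(y)=\sum_{1\le|u|\le s}e(uy)/u$ are uniformly bounded. Their part with $u>0$ has modulus $\gtrsim\log s$ for $|y|\le1/(6s)$. In (12), use for all large $s$ the translates of
$$\frac{2^{-ms}}{\log s}\,H_{N_s,1/2}(x)\,q_s(x_d).$$
The corresponding sets have measure $\gtrsim1/s$, so the same argument gives divergence almost everywhere. The estimate (13), with $p=\infty$ and $\alpha_s=2^{-ms}/\log s$, gives the stated modulus of continuity.

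This completes the proofs of Theorems 1 and 3. ∎
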